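\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\af}{\mathrm{af}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
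\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[A birational Peterson theorem]{A birational Peterson theorem and quantum Steenrod operations of $G/P$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peterson's theorem, proved by Lam and Shimozono, equates each three-point Gromov-Witten invariant of a flag variety $G/P$ with a Schubert structure constant in the homology of the affine Grassmannian. We prove the theorem for the varieties behind these numbers. Over any field, the variety of rational curves in $G/P$ satisfying Schubert conditions is birational to the corresponding intersection of affine Schubert cells, compatibly with permutations and rotations of the marked points. For an enumerative problem with general flags, the two solution schemes are isomorphic. For arbitrary flags we give an exact comparison in the Grothendieck ring of varieties.

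It follows that Peterson's map respects power operations as well as products. We obtain a closed formula for the equivariant quantum Steenrod operations of all Schubert classes, for every $G/P$ and every prime. We also lift the $K$-theoretic Peterson theorem to an isomorphism of equivariant complexes of coherent sheaves.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $G/P$ is a flag variety of a simple, simply-connected group $G$ with maximal torus $T$, and $\Gr$ is the affine Grassmannian of $G$. Lam and Shimozono \cite{LS} proved Peterson's assertion that the map $\Psi:H_*^T(\Gr)\to QH_T^*(G/P)[q^{-1}]$ given on Schubert classes by
\begin{equation}\label{E:Psi}
\Psi(\xi_{ut_\la})=
\begin{cases}
q^\la\sigma^u&\text{if }ut_\la\in (W^P)_\af,\\
0&\text{otherwise}
\end{cases}
\end{equation}
is a ring homomorphism, which becomes an isomorphism after dividing by its kernel and localizing. Thus the number of rational curves satisfying given Schubert conditions equals the number of points in an intersection of affine Schubert cells. We show that the curves and the points themselves correspond. For any number of marked points, in any dimension and over any field, the two incidence varieties are birational, by an explicit map which respects their symmetries (Theorem~\ref{thm:main}). When some of the affine classes lie in the kernel of $\Psi$, the affine variety is instead birational to the product of a space of curves with an affine space.

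Peterson's theorem has by now several proofs and extensions. Leung and Li \cite{LL} treated $G/B$ by localization. Chow \cite{Cho} realized $\Psi$ as a Seidel homomorphism, defined by counting sections of $G/P$-bundles. This approach was extended to include loop rotation and reductive groups in \cite{GMP,CCL}. The $K$-theoretic analogue conjectured in \cite{LLMS} was proved by Kato \cite{Kat1,Kat2}, and by another method by Chow and Leung \cite{CL}. These results compare classes in cohomology or $K$-theory. At the level of varieties, Braverman and Finkelberg \cite{BF} constructed birational maps from transversal slices in $\Gr$ to spaces of based quasimaps to $G/B$, and He and Yu \cite{HY} recently gave an affine realization of tilted Richardson varieties. The construction of \cite{BF} is the closest antecedent of ours. Here we carry along Schubert conditions at all marked points, allow any parabolic subgroup, and make no regularity assumption on the coweights.

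The birational theorem contains the cohomological and $K$-theoretic Peterson theorems (Remarks~\ref{R:LS} and \ref{R:Kato}), and strengthens them in three ways. First, corresponding enumerative problems have isomorphic solution schemes. They therefore have the same Galois group, the same number of real solutions, and the same multiplicities in positive characteristic (Corollary~\ref{cor:enum}).

Second, the structure constants agree as integral cohomology classes on the configuration space of the marked points, equivariantly for $T$, for rotations and for permutations (Theorem~\ref{thm:classes}). These classes contain the quantum Steenrod operations $Q\Sigma$ of Fukaya, Wilkins and Seidel \cite{Fuk,Wil,SW}. For every prime $p$ and every $\xi=\sum_\la c_\la t_\la\in H_*^T(\Gr;\F_p)$, Theorem~\ref{thm:steenrod} shows that
\[
Q\Sigma_{\Psi(\xi)}\quad\text{corresponds under $\Psi$ to multiplication by}\quad \sum_\la \St(c_\la)\,t_{p\la}.
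\]
The operation on the right is the torus-equivariant form of Lonergan's Frobenius map \cite{Lon}. Earlier approaches to $Q\Sigma$ use the quantum connection and, for divisor classes, its $p$-curvature \cite{SW,Lee}. Bai and Lee \cite{BL} relate Steenrod operations to Frobenius-constant quantizations for mirror pairs of symplectic resolutions. Our formula applies directly to each Schubert class and includes the small primes.

Third, the $K$-theoretic theorem, an equality of Euler characteristics, comes from an isomorphism of equivariant complexes (Theorem~\ref{thm:derived}).

One cannot replace ``birational'' by ``isomorphic'' (Example~\ref{X:SL2}). In Section~\ref{S:special} we determine the difference exactly for $G/B$. This expresses the class of any of our spaces of curves in the Grothendieck ring of varieties through affine ones, for any $P$ and for flags in any position. A further strengthening, which we do not prove, would be a chain-level equivalence of framed $E_2$-algebras.

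The proof is a comparison of Hecke modifications of $G$-bundles and of $P$-bundles on $\PP^1$, and uses no Chevalley formula. The local input is an Iwahori version of the description of the extreme intersections of spherical and semi-infinite orbits \cite{MV}, used as in the theory of geometric Eisenstein series \cite{BG}. The global input is that a generic $P$-bundle of suitable degree can be recovered from its $G$-bundle. The use of generic Levi bundles goes back to Woodward \cite{Woo}.

\section{Affine Weyl group}
\subsection{Notations}
Until Section~\ref{S:QH}, $k$ is an arbitrary field and $G$ is split over $k$. Let $B$ and $B_-$ be opposite Borel subgroups containing $T$, and let $U_-$ be the unipotent radical of $B_-$. Write $R=R^+\sqcup R^-$ for the roots, $Q$ and $Q^\vee$ for the root and coroot lattices, and $W$ for the Weyl group.

It is convenient to take $P\supset B_-$. Its Levi factor $L_P\supset T$ has roots $R_P$, coroot lattice $Q_P^\vee$ and Weyl group $W_P$, so the roots of $P$ are $R^-\cup R_P$. Let $W^P$ be the set of minimal representatives of $W/W_P$. In $X=G/P$ we have the cells
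\[
\mathring X^u=BuP/P,\qquad \mathring X_u=B_-uP/P\qquad(u\in W)
\]
with closures $X^u$ and $X_u$. For $u\in W^P$ these have codimension and dimension $\ell(u)$ respectively.

\subsection{Grassmannian elements}
Let $\K=k((t))$, $\OO=k[[t]]$ and $\Gr=G(\K)/G(\OO)$. Let $I\subset G(\OO)$ be the preimage of $B$ under evaluation at $0$, and let $I_-\subset G(k[t^{-1}])$ be the preimage of $B_-$ under evaluation at $\infty$. The real affine root $\gamma=\al+m\delta$ has finite part $\bar\gamma=\al$ and root subgroup $U_\gamma=U_\al(kt^m)$. The translation $t_\la\in W_\af=W\ltimes Q^\vee$ is represented by $\la(t)^{-1}$, so that
\[
ut_\la\cdot(\al+m\delta)=u\al+(m-\ip{\la,\al})\delta .
\]
Let $\Inv(x)$ be the set of affine roots $\gamma>0$ with $x\gamma<0$.

The set $W_\af^-$ of Grassmannian elements consists of the $x$ with $x\al>0$ for all $\al\in R^+$. Since $x(\al+m\delta)=x\al+m\delta$, we have
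\begin{equation}\label{E:grass}
\bar\gamma\in R^-\qquad\text{for all }x\in W_\af^-\text{ and }\gamma\in\Inv(x).
\end{equation}
For $x\in W_\af^-$ the cell $\Omega_x=IxG(\OO)/G(\OO)$ is an affine space of dimension $\ell(x)$.

For $x\in W_\af$ define
\[
e(x)=\#\{\gamma\in\Inv(x)\mid\bar\gamma\in R_P\},\qquad (W^P)_\af=\{x\mid e(x)=0\}.
\]
Every left coset of $W_P\ltimes Q_P^\vee$ contains exactly one element of $(W^P)_\af$ \cite[Section 10.3]{LS}. Thus $wt_\nu\mapsto(wW_P,\nu)$ is a bijection from $(W^P)_\af$ to $W/W_P\times Q^\vee/Q_P^\vee$.

Call $\kappa\in Q^\vee$ \emph{deep} if $\ip{\kappa,\al}=0$ for $\al\in R_P$ and $\ip{\kappa,\al}\ll0$ for $\al\in R^+\setminus R_P$. Then $e(zt_\kappa)=e(z)$ for all $z$. Moreover, any given $z\in(W^P)_\af$ satisfies $zt_\kappa\in W_\af^-$ once $\kappa$ is deep enough.

\section{Two incidence varieties}\label{S:inc}
Let $C_n$ be the variety of $n$-tuples $a=(a_1,\dots,a_n)$ of distinct points of $\A^1=\PP^1\setminus\{\infty\}$. Both varieties will lie over
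\[
\cF=C_n\times(G/B)^n,
\]
whose points we write as $s=(a,g_1B,\dots,g_nB)$. A subscript $s$ denotes the fibre over $s$.

\subsection{The quantum side}
A $P$-bundle on $\PP^1$ has a degree in $Q^\vee/Q_P^\vee$, normalized so that the bundle with transition function $t_\nu$ at $0$ has degree $\nu$. A map $f:\PP^1\to X$ is a $P$-reduction of the trivial $G$-bundle, and its degree in this sense is the usual one. Let $\Map_d$ be the scheme of maps of degree $d$. For $\bu\in W^n$ and $w\in W$ put
\[
\cQ_P(\bu;w,d)=\{(s,f)\in\cF\times\Map_d\mid f(a_i)\in g_i\mathring X^{u_i}\text{ for all }i,\ f(\infty)\in\mathring X_w\}.
\]
If $\bx=(x_1,\dots,x_n)$ with $x_i=u_it_{\la_i}$, and $z=wt_\nu$, we abbreviate
\[
\cQ(\bx;z)=\cQ_P(\bu;w,d),\qquad d=\nu-\la_1-\dots-\la_n \bmod Q_P^\vee .
\]
Every $\cQ_P(\bu;w,d)$ arises in this way with $x_i,z\in W_\af^-\cap(W^P)_\af$. Indeed, we may assume $u_i\in W^P$ and take $x_i=u_it_\kappa$ and $z=z_0t_{n\kappa}$, where $\kappa$ is deep and $z_0\in(W^P)_\af$ corresponds to $(wW_P,d)$. Equal $u_i$ then give equal $x_i$, so no symmetry is lost.

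\subsection{The affine side}
Let $\fB$ be the stack of $G$-bundles on $\PP^1$ with a $B_-$-reduction of the fibre at $\infty$. By the Birkhoff decomposition its points are the double cosets $I_-zG(\OO)$ for $z\in W_\af^-$. The corresponding stratum $\fB^z$ has codimension $\ell(z)$, and is the classifying stack of $I_-\cap zG(\OO)z^{-1}$. This group is smooth and connected, and is generated by $T$ and the affine root subgroups it contains.

We identify the affine Grassmannian at $a_i$ with $\Gr$ using the coordinate $t-a_i$. A tuple $L\in\Gr^n$ determines a $G$-bundle on $\PP^1$ trivialized off the $a_i$ \cite{BeL}. With the reduction $B_-$ at $\infty$, this is a point $\gl(a,L)$ of $\fB$. For $x_i,z\in W_\af^-$ put
\[
\cA(\bx;z)=\{(s,L)\in\cF\times\Gr^n\mid L_i\in g_i\Omega_{x_i}\text{ for all }i,\ \gl(a,L)\in\fB^z\}.
\]
As we recall in Section~\ref{S:QH}, this variety computes the coefficient of $\xi_z$ in the Pontryagin product $\xi_{x_1}\cdots\xi_{x_n}$.

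Both $\cQ(\bx;z)$ and $\cA(\bx;z)$ are given their scheme structures as fibre products. Let $\fS_\bx$ be the stabilizer of $\bx$ in the symmetric group. The group
\[
\mathbb{G}=B_-\times\mathrm{Aut}(\A^1)\times\fS_\bx
\]
acts on both schemes and on $\cF$, where $\mathrm{Aut}(\A^1)$ denotes the group of affine transformations.

\section{Parabolic reductions}
\subsection{Reductions on a disc}
For $x=ut_\la\in W_\af^-$ define
\[
K_x=G(\OO)\cap x^{-1}Ix,\qquad K_x^P=P(\OO)\cap x^{-1}Ix,\qquad I_u=I\cap uP(\OO)u^{-1}.
\]

\begin{lem}\label{lem:local}
Let $x=ut_\la\in W_\af^-$.
\begin{enumerate}
\item The map $P(\OO)/K^P_x\to G(\OO)/K_x$ is an open immersion of smooth irreducible varieties.
\item The group $I_u$ contains $xK_x^Px^{-1}$, and $I_u/xK_x^Px^{-1}\cong\A^{e(x)}$.
\end{enumerate}
\end{lem}
\begin{proof}
The map in (1) is the inclusion of a $P(\OO)$-orbit into a $G(\OO)$-orbit of $G(\K)/I$. Let $N$ be the unipotent group with roots $R^+\setminus R_P$. By \eqref{E:grass}, $N(\OO)\subset K_x$. So the $P(\OO)$-orbit is the image of $P(\OO)N(\OO)$. This set is open in $G(\OO)$, because $P\times N\to G$ is an open immersion.

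For (2), note that $P(\K)\cap G(\OO)=P(\OO)$ and $t_\la\in P(\K)$. Hence $I_u=I\cap xP(\K)x^{-1}$, and the stabilizer in $I_u$ of the point $xG(\OO)$ is $xK^P_xx^{-1}$. The group $I_u$ is the product of $T(\OO)$ and the $U_\beta$ such that $\beta>0$ and $x^{-1}\beta$ has finite part in $R^-\cup R_P$. Such a subgroup $U_\beta$ moves the point $xG(\OO)$ exactly when $\gamma=-x^{-1}\beta$ lies in $\Inv(x)$. In that case $-\bar\gamma\in R^+$ by \eqref{E:grass}, so the condition on the finite part says that $\bar\gamma\in R_P$. There are $e(x)$ such roots $\beta$. They form a closed set of roots, and the unipotent group that they define acts simply transitively on the orbit.
\end{proof}

\subsection{Reductions on the projective line}
Let $z=wt_\nu$. Let $\fB_P$ be the stack of $P$-bundles on $\PP^1$ of degree $\nu$, together with a $B_-$-reduction at $\infty$ of the induced $G$-bundle relative to which the $P$-reduction lies in $\mathring X_w$. The second datum is the same as a reduction of the fibre at $\infty$ from $P$ to $P\cap w^{-1}B_-w$. The stack of $P$-bundles of given degree is smooth and connected \cite{Hof}, so $\fB_P$ is smooth and irreducible.

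\begin{lem}\label{lem:global}
Let $z\in W_\af^-\cap(W^P)_\af$. Then $\fB_P$ has a dense open substack $\fB_P^\circ$ with a single point, and extension of structure group is an isomorphism $\fB_P^\circ\to\fB^z$. If $P=B_-$ then $\fB_P^\circ=\fB_P$.
\end{lem}
\begin{proof}
Let $E_z\in\fB_P$ be the bundle with transition function $t_\nu$ at $0$ and with the flag $w^{-1}B_-$ at $\infty$. Changing the trivialization away from $0$ by $w$ shows that its image in $\fB$ is the point $z$.

The sheaf of infinitesimal automorphisms of $E_z$ splits under $T$ as
\[
\cV=(\mathrm{Lie}\,T\otimes\OO_{\PP^1})\oplus\bigoplus_{\al\in R^-\cup R_P}\cL_\al ,
\]
with line bundles $\cL_\al$. The section of $\cL_\al$ corresponding to $\al+m\delta$ is regular at $0$ if and only if $m\ge0$. It is regular at $\infty$ if and only if $z(\al+m\delta)<0$. So $H^1(\cL_\al)$ has a basis indexed by the $m<0$ with $z(\al+m\delta)>0$. For such an $m$, the root $-\al-m\delta$ would be an inversion of $z$ with finite part in $R^+\cup R_P$. This is excluded by \eqref{E:grass} and $e(z)=0$. Hence $H^1(\cV)=0$, and $E_z$ defines an open substack $\fB_P^\circ$, namely the classifying stack of $\mathrm{Aut}(E_z)$. It is dense because $\fB_P$ is irreducible.

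The group $I_-\cap zG(\OO)z^{-1}$ is generated by $T$ and the $U_{z(\al+m\delta)}$ with $m\ge0$ and $z(\al+m\delta)<0$. Since $z\in W_\af^-$, these have $\al\in R^-$. They therefore lie in $zP(\OO)z^{-1}$ and preserve the $P$-reduction. So $E_z$ has the same automorphism group in $\fB_P$ as in $\fB$, which proves that $\fB^\circ_P\cong\fB^z$.

Finally let $P=B_-$. Conjugation by a cocharacter contracting $U_-$ degenerates any point of $\fB_P$ to the point induced from its associated $T$-bundle. A $T$-bundle on $\PP^1$ is determined by its degree, so this limit is $E_z$. As $E_z$ is an open point, there is no other.
\end{proof}

\section{Birational Peterson theorem}
\begin{thm}\label{thm:main}
Let $x_1,\dots,x_n\in W_\af^-$ and $z\in W_\af^-\cap(W^P)_\af$, and put $e=\sum_ie(x_i)$. Then $\cQ=\cQ(\bx;z)$ and $\cA=\cA(\bx;z)$ are either both empty, or both smooth and irreducible. There are $\mathbb{G}$-equivariant maps over $\cF$
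\[
\cQ\longleftarrow\cR\supset\cR^\circ\longrightarrow\cA ,
\]
where $\cR\to\cQ$ is a Zariski locally trivial bundle with fibre $\A^e$, the subset $\cR^\circ$ is dense and open in $\cR$, and $\cR^\circ\to\cA$ is an open immersion with dense image. If $P=B_-$ then $\cR^\circ=\cR=\cQ$.

In particular, if all $x_i$ lie in $(W^P)_\af$, then $\cQ$ and $\cA$ are equivariantly birational over $\cF$. The same statements hold over each fixed $a\in C_n(k)$, with $\mathbb{G}$ replaced by the stabilizer of $a$.
\end{thm}
\begin{proof}
Write $x_i=u_it_{\la_i}$ and $z=wt_\nu$. All conditions on trivializations below are imposed fppf-locally on the base.

Let $\fB'$ be the stack of tuples $(a,E',\beta_1,\dots,\beta_n,\beta_\infty)$, where $a\in C_n$, $E'$ is a $G$-bundle on $\PP^1$, $\beta_i$ is a $B$-reduction at $a_i$, and $\beta_\infty$ is a $B_-$-reduction at $\infty$. The trivial bundle has no deformations and has automorphism group $G$. So the locus where $E'$ is trivial is an open substack isomorphic to $[\cF/B_-]$. It follows that pullback along $\cF\to\fB'$ takes a smooth irreducible stack to one that is smooth and irreducible or empty, and takes dense open substacks to dense open substacks.

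Let $\fH$ classify a point of $\fB'$, a second $G$-bundle $E$, and an isomorphism $\varphi:E\to E'$ off the $a_i$, such that
\[
\varphi=x_i,\qquad\beta_i=B
\]
in suitable trivializations of $E$ and $E'$ on the formal disc at $a_i$. Transporting $\beta_\infty$ to $E$ gives a map $\fH\to C_n\times\fB$. The trivializations of $E$ which occur at $a_i$ form a $K_{x_i}$-torsor. Conversely, such reductions from $G(\OO)$ to the $K_{x_i}$ determine $(E',\beta_i,\varphi)$ by gluing. Thus
\begin{equation}\label{E:H}
\fH\to C_n\times\fB\quad\text{is a bundle with fibre}\quad\prod_iG(\OO)/K_{x_i}.
\end{equation}
The preimage $\fH^z$ of $\fB^z$ is therefore smooth and irreducible. By definition, its pullback to $\cF$ is $\cA$.

Now let $\fH_P$ classify the same data with $E,E'$ replaced by $P$-bundles $E_P,E'_P$ and with $\varphi$ an isomorphism of $P$-bundles. The $\beta_i$ remain reductions of the induced $G$-bundle. We require that $(E_P,\beta_\infty)\in\fB_P$, and that
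\[
\varphi=t_{\la_i},\qquad\beta_i=u_i^{-1}B
\]
in suitable trivializations of $E_P$ and $E'_P$ at $a_i$. Extending the structure group, and changing the trivialization of $E'$ by $u_i$, gives a map $\fH_P\to\fH$ over $\fB'$. The trivializations of $E_P$ which occur at $a_i$ form a $K^P_{x_i}$-torsor, so
\[
\fH_P\to C_n\times\fB_P\quad\text{is a bundle with fibre}\quad\prod_iP(\OO)/K^P_{x_i}.
\]
Hence $\fH_P$ is smooth and irreducible. By Lemma~\ref{lem:local}(1), the map
\[
\fH_P\to\fH\times_\fB\fB_P
\]
is an open immersion. Let $\fH_P^\circ\subset\fH_P$ be the preimage of $\fB_P^\circ$. By Lemma~\ref{lem:global}, $\fH\times_\fB\fB_P^\circ=\fH^z$. So $\fH_P^\circ$ is a nonempty, hence dense, open substack of both $\fH_P$ and $\fH^z$.

Next we forget $E_P$ instead of $E'_P$. Let $\fB'_P$ classify a point of $\fB'$ and a $P$-reduction $E'_P$ of $E'$ of degree $d=\nu-\sum\la_i$, which lies in $\mathring X^{u_i}$ relative to $\beta_i$ and in $\mathring X_w$ relative to $\beta_\infty$. Its pullback to $\cF$ is $\cQ$. The modification at $a_i$ changes the degree by $\la_i$, so we have a map $\fH_P\to\fB'_P$. Given a point of $\fB_P'$, we can trivialize $E'$ on the disc at $a_i$ so that $\beta_i=B$ and $E'_P$ is the constant reduction $u_iP$. These trivializations form an $I_{u_i}$-torsor, and two of them define the same modification exactly when they differ by $x_iK^P_{x_i}x_i^{-1}$. By Lemma~\ref{lem:local}(2), $\fH_P\to\fB'_P$ is a bundle with fibre $\A^e$.

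Let $\cR$ and $\cR^\circ$ be the pullbacks of $\fH_P$ and $\fH_P^\circ$ to $\cF$. The bundle $\cR\to\cQ$ is Zariski locally trivial because its structure group is split connected solvable. If $P=B_-$, then $e=0$ and $\fB_P^\circ=\fB_P$.

The construction is unchanged by rescaling the local coordinates, which only multiplies $t_{\la_i}$ by an element of $T$. It is also unchanged by permuting points with equal $x_i$, and $\fB_P^\circ$ is the unique open point of $\fB_P$. This gives the equivariance. The argument applies verbatim with $a$ fixed.
\end{proof}

When $e=0$ the birational map is explicit. Write the germ of $f$ at $a_i$ as $g_ih_iu_iP$ with $h_i\in I$. Then
\[
L_i=g_ih_ix_iG(\OO),
\]
which depends only on a finite jet of $f$ at $a_i$.

\begin{cor}\label{cor:enum}
Let $x_1,\dots,x_n,z\in W_\af^-\cap(W^P)_\af$ and $a\in C_n(k)$. For general flags, $\cQ_s$ and $\cA_s$ have a dense open subscheme in common. If $\ell(z)=\sum_i\ell(x_i)$, then the two families are finite and isomorphic over a dense open subset of $(G/B)^n$.
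\end{cor}
\begin{proof}
By \eqref{E:H}, the two irreducible varieties over $a$, if nonempty, have dimension $\dim(G/B)^n+\sum\ell(x_i)-\ell(z)$. The complements of $\cR^\circ$ in them have smaller dimension. So these complements contain no component of a general fibre, and they do not dominate $(G/B)^n$ when $\ell(z)=\sum\ell(x_i)$.
\end{proof}

\begin{ex}\label{X:SL2}
Let $G=SL_2$, $P=B_-$, $n=1$, $x=t_{-\al^\vee}$, $z=\id$ and $s=(0,B)$. This $s$ lies in the open $\mathbb{G}$-orbit of $\cF$. The fibre $\cQ_s$ consists of the isomorphisms $\PP^1\to X$ sending $\infty$ to one $T$-fixed point and not sending $0$ to the other. So $\cQ_s\cong\Gm\times\Gm$. The fibre $\cA_s$ consists of the points $(1+t^{-1}N)G(\OO)$, where $N\neq0$ is nilpotent and its kernel differs from a fixed line. So $\cA_s\cong\A^1\times\Gm$, and the two varieties are not isomorphic.
\end{ex}

\section{Flags in special position}\label{S:special}
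In this section $s\in\cF(k)$ is arbitrary. Two schemes of finite type are \emph{piecewise isomorphic} if they have finite stratifications with isomorphic reduced strata. A morphism which is bijective on $F$-points for every field $F\supset k$ gives a piecewise isomorphism.

\subsection{Borel case}
Let $P=B_-$. For $x\in W_\af^-$ and $y\in W_\af$ define
\[
Z_{x,y}=\Omega_x\cap yU_-(\K)G(\OO)/G(\OO).
\]
This intersection of a Schubert cell with a semi-infinite orbit is empty for all but finitely many $y$. It is a disjoint union of pieces $\A^i\times\Gm^j$ indexed by folded galleries; see \cite[Section 6]{GHKR} and \cite{PRS}.

\begin{thm}\label{thm:exact}
Let $P=B_-$ and $x_1,\dots,x_n,z\in W_\af^-$. Then $\cA(\bx;z)_s$ is piecewise isomorphic to
\[
\coprod_{\by\in W_\af^n}\cQ(\by;z)_s\times Z_{x_1,y_1}\times\dots\times Z_{x_n,y_n}.
\]
\end{thm}
\begin{proof}
Let $z=wt_\nu$. By Lemma~\ref{lem:global}, $\fB_P\cong\fB^z$. So an $F$-point of $\cA(\bx;z)_s$ is the same as a tuple $L_i\in g_i\Omega_{x_i}$ together with a $P$-reduction of the bundle $E=\gl(a,L)$ which has degree $\nu$ and lies in $\mathring X_w$ at $\infty$. Since $X$ is projective, $P$-reductions of $E$ correspond bijectively to $P$-reductions of the trivial bundle, that is, to maps $f:\PP^1\to X$.

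Let $v_i\in W$ be such that $f(a_i)\in g_i\mathring X^{v_i}$. Change the trivialization at $a_i$ by an element of $g_iI$ so that the flag is $B$ and $f$ is the constant $v_iP$. By the Iwasawa decomposition, $L_i$ then lies in $Z_{x_i,y_i}$ for a unique $y_i$ of the form $v_it_{\mu_i}$. The reduction of $E$ has degree $\deg f+\sum\mu_i$, so the conditions on it say exactly that $f\in\cQ(\by;z)_s$.

For each $\by$, form the bundle over $\cQ(\by;z)_s$ with fibre $\prod_iZ_{x_i,y_i}$ associated with the $\prod_iI_{v_i}$-torsor of these trivializations. We have shown that the disjoint union of these bundles maps to $\cA(\bx;z)_s$ bijectively on $F$-points. Each bundle is Zariski locally trivial, as in Theorem~\ref{thm:main}.
\end{proof}

In Example~\ref{X:SL2} the theorem cuts $\A^1\times\Gm$ into $\Gm\times\Gm$ and a copy of $Z_{x,\id}=\Gm$ lying over a constant map.

\subsection{Parabolic case}
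The next statement is a stratified form of the comparison in \cite{Woo}.

\begin{prop}\label{prop:woo}
The fibre $\cQ_P(\bu;w,d)_s$ is piecewise isomorphic to the disjoint union of the $\cQ_{B_-}(\bu';w',d')_s$, taken over all $u_i'\in u_iW_P$, $w'\in wW_P$ and $d'\in d+Q_P^\vee$ such that $w't_{d'}\cdot\al>0$ for every $\al\in R_P\cap R^+$.
\end{prop}
\begin{proof}
We may assume $w\in W^P$. A map $f\in\cQ_P(\bu;w,d)_s$ gives an $L_P$-bundle on $\PP^1$. This bundle has a Borel reduction at $\infty$, because $P\cap w^{-1}B_-w$ projects onto $L_P\cap B_-$. Lifts of $f$ to $G/B_-$ are the Borel reductions of this $L_P$-bundle. A lift of degree $d'$ and with position $w'$ at $\infty$ determines an element $z'=w^{-1}w't_{d'}$ of $W_P\ltimes Q^\vee$. The stated condition says that $z'$ is Grassmannian for $L_P$.

The proof of the Borel case of Lemma~\ref{lem:global} applies to the reductive group $L_P$. It shows that, for Grassmannian $z'$, such a reduction exists exactly when the $L_P$-bundle lies in the Birkhoff stratum of $z'$, and that it is then unique. So $f$ has exactly one lift of the stated kind, over any field. Only finitely many strata occur, since $\cQ_P(\bu;w,d)_s$ is of finite type.
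\end{proof}

\begin{cor}\label{cor:motivic}
In the Grothendieck ring of $k$-varieties, the class of $\cQ_P(\bu;w,d)_s$ is a linear combination of classes $[\cA(\bx;z)_s]$. The coefficients are integer polynomials in $[\A^1]$ that do not depend on $s$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:woo} we may assume $P=B_-$. Choose $\bx$ and $z$ as in Section~\ref{S:inc}, so that $x_i=u_it_\kappa$ with $\kappa$ regular antidominant. Suppose that $Z_{x_i,y}\ne\emptyset$ for $y=vt_\mu$. By \cite[Theorem 3.2]{MV}, $\mu-\kappa$ is a sum of positive coroots, and if $\mu=\kappa$ then $Z_{x_i,y}$ is the single point $yG(\OO)$. In the latter case $yW=x_iW$, so $y=x_i$. Theorem~\ref{thm:exact} therefore writes $[\cA(\bx;z)_s]$ as $[\cQ(\bx;z)_s]$ plus terms involving curves of smaller degree. Induct on $d$.
\end{proof}

\section{Application to quantum cohomology}\label{S:QH}
From now on $k=\C$. The torus $T$ acts through its adjoint quotient $\bar T$, which acts on all our spaces and stacks by conjugation. The group $\Gm\subset\mathrm{Aut}(\A^1)$ scales $t$ by the character $\delta$. We identify a character $\gamma$ with the first Chern class of the representation $-\gamma$; with this choice our signs agree with \cite{LS}. Let $S=H^*_{\bar T}(\mathrm{pt};\Z)=\mathrm{Sym}(Q)$. Statements for $T$ follow by extension of scalars.

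\subsection{Schubert classes}
Let $\sigma^u=[X^u]$ and $\xi_x=[\ol\Omega_x]\in H_*^{\bar T\times\Gm}(\Gr)$. We recall their localization from \cite{KK,Kum}. A reduced word $x=r_{i_1}\cdots r_{i_l}$ gives a Bott-Samelson resolution $\Sigma_x\to\ol\Omega_x$. Its fixed points are indexed by $\epsilon\in\{0,1\}^l$, with tangent Euler classes $\mathrm{eu}(\epsilon)=\prod_jr_{i_1}^{\epsilon_1}\cdots r_{i_j}^{\epsilon_j}\al_{i_j}$. Writing $t_\mu$ also for the class of the fixed point $t_\mu G(\OO)$, we have
\begin{equation}\label{E:KK}
\xi_x=\sum_\mu c_x^\mu\,t_\mu,\qquad
c^\mu_x=\sum_{\epsilon:\ r_{i_1}^{\epsilon_1}\cdots r_{i_l}^{\epsilon_l}\in t_\mu W}\frac1{\mathrm{eu}(\epsilon)} .
\end{equation}
Let $\xi^z$ be the equivariant class of the closure $\ol{\fB^z}$ in $\fB$. The pullbacks of these classes to $\Gr$ are dual to the $\xi_z$, so that $t_\mu=\sum_z\xi^z(t_\mu)\xi_z$.

We multiply sums as in \eqref{E:KK} by the rule $(ct_\la)(c't_\mu)=c\,(t_\la\cdot c')\,t_{\la+\mu}$. At $\delta=0$ this is the Pontryagin product. For antidominant $\kappa$ the class $\xi_{t_\kappa}$ is $W$-invariant and $\ell(yt_\kappa)=\ell(y)+\ell(t_\kappa)$ for $y\in W_\af^-$, whence $\xi_y\xi_{t_\kappa}=\xi_{yt_\kappa}$. Extend \eqref{E:Psi} linearly over $S[\delta]$. For deep $\kappa$ we then have
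\begin{equation}\label{E:shift}
\Psi(\eta\,\xi_{t_\kappa})=q^\kappa\,\Psi(\eta)\qquad\text{for all }\eta\in H_*^{\bar T\times\Gm}(\Gr).
\end{equation}

\subsection{Structure constants over the configuration space}
Let $\bx$ and $z$ be as in Theorem~\ref{thm:main}, and put $\Gamma=\bar T\times\Gm\times\fS_\bx$.

In the Kontsevich space $\ol M_{0,n+1}(\PP^1\times X,(1,d))$, let $\ol M_d$ be the locus where the last marked point lies over $\infty$ and the others lie over distinct points of $\A^1$. It has quotient singularities and is projective over $C_n$, and $\Map_d$ is dense in each fibre; see \cite{FP}. Let $\ev:\ol M_d\to X^{n+1}$ be the evaluation map. Pushing forward to $C_n$, define classes in $H^*_\Gamma(C_n;\Z)$ by
\begin{align*}
\mathsf c(\bx;z)&=\int_{\ol M_d/C_n}\ev^*[X^{u_1}\times\dots\times X^{u_n}\times X_w],\\
\mathsf b(\bx;z)&=\int_{\ol\Omega_{x_1}\times\dots\times\ol\Omega_{x_n}}\gl^*\xi^z .
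\end{align*}
The second definition makes sense for all $z\in W_\af^-$.

Let $\ol\cQ\subset\ol M_d\times(G/B)^n$ be defined by $\ev_i\in g_iX^{u_i}$ and $\ev_{n+1}\in X_w$. Let $\cY\to\cF$ be the family with fibres $\prod_ig_i\ol\Omega_{x_i}$, and let $\ol\cA\subset\cY$ be the preimage of $\ol{\fB^z}$. Both are projective over $\cF$, and we write $\pi$ for either projection.

\begin{lem}\label{lem:compact}
The schemes $\ol\cQ$ and $\ol\cA$ are reduced, have rational singularities, and contain $\cQ$ and $\cA$ as dense open subsets. Their fundamental classes and structure sheaves are the pullbacks, respectively the derived pullbacks, of those of the conditions defining them.
\end{lem}
\begin{proof}
The map $\ev_{n+1}:\ol M_d\to X$ is $G$-equivariant, hence Zariski locally trivial. For $p\in X$, the set of $gB$ with $p\in gX^u$ is a translate of a Schubert variety of $G/B$, and these sets form a locally trivial family over $X$. So, locally, $\ol M_d\times(G/B)^n$ is the product of a fibre of $\ev_{n+1}$ with $X\times(G/B)^n$, and $\ol\cQ$ is the product of that fibre with Schubert varieties. All assertions on $\ol\cQ$ follow.

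As in \eqref{E:H}, $\cY$ is a $B_-$-torsor over an open substack of a bundle over $C_n\times\fB$. The fibre is now the product of the closures of the $G(\OO)x_i^{-1}I/I$. These are Schubert varieties of $G(\K)/I$, and have rational singularities \cite{Kum}. In particular $\cY\to\fB$ is flat. It remains to see that $\ol{\fB^z}$ has rational singularities. The maps from the $G(\OO)$-orbits of $\Gr$ to $\fB$ cover $\fB$, and they are smooth because $\mathrm{Lie}\,G(\OO)+\mathrm{Lie}\,I_-=\mathrm{Lie}\,G(\K)$. The preimage of $\ol{\fB^z}$ in such an orbit is open in an affine Richardson variety, and these have rational singularities \cite{KS}.
\end{proof}

\begin{thm}\label{thm:classes}
Let $x_1,\dots,x_n\in W_\af^-$ and $z\in W_\af^-\cap(W^P)_\af$. In $H^*_\Gamma(C_n;\Z)$ we have
\[
\mathsf b(\bx;z)=
\begin{cases}
\mathsf c(\bx;z)&\text{if all }x_i\in(W^P)_\af,\\
0&\text{otherwise.}
\end{cases}
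\]
\end{thm}
\begin{proof}
Consider the $\Gamma$-equivariant section $C_n\to\cF$, $a\mapsto(a,B,\dots,B)$. By Lemma~\ref{lem:compact} and base change, $\mathsf b$ and $\mathsf c$ are the pullbacks along it of the classes of the cycles $\pi_*[\ol\cA]$ and $\pi_*[\ol\cQ]$. Apply Theorem~\ref{thm:main}. If $e=0$, the two varieties are birational over $\cF$, so the two cycles are equal. If $e>0$, then $\cA\to\cF$ factors on a dense open set through a variety of smaller dimension, so $\pi_*[\ol\cA]=0$.
\end{proof}

\begin{remark}\label{R:LS}
Restrict to a point of $C_n$ and to the group $\bar T$. The fixed point $(t_{\mu_1},\dots,t_{\mu_n})$ defines the same $T$-bundle as $t_{\mu_1+\dots+\mu_n}$. So by localization $\mathsf b(\bx;z)$ becomes the coefficient of $\xi_z$ in $\xi_{x_1}\cdots\xi_{x_n}$. For $n=2$ the fibre of $\ol M_d$ maps birationally to $\ol M_{0,3}(X,d)$, so $\mathsf c(\bx;z)$ becomes the coefficient of $q^d\sigma^w$ in $\sigma^{u_1}*\sigma^{u_2}$. Hence $\Psi(\xi_{x_1}\xi_{x_2})$ and $\Psi(\xi_{x_1})*\Psi(\xi_{x_2})$ have the same coefficient at each $z\in W_\af^-\cap(W^P)_\af$. Replacing $x_2$ by $x_2t_\kappa$ with $\kappa$ deep, and using \eqref{E:shift}, gives the same at every $z\in(W^P)_\af$. This recovers the main theorem of \cite{LS}.
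\end{remark}

\subsection{Quantum Steenrod operations}
For $m\geq1$ let $\zeta$ be a primitive $m$-th root of unity, and put
\[
a^{(m)}=(1,\zeta,\dots,\zeta^{m-1},0)\in C_{m+1},\qquad \bx=(x,\dots,x,y).
\]
The point $a^{(m)}$ is fixed by a subgroup $\boldsymbol\mu_m\subset\Gm\times\fS_\bx$, which rotates $\A^1$ and permutes the first $m$ points. Restricting Theorem~\ref{thm:classes} to this point compares the $m$-th cyclic power operations of the two rings, with coefficients in $S[\delta]/(m\delta)$. The case $m=1$ is Remark~\ref{R:LS}.

Now let $m=p$ be prime and let $S_p=S\otimes\F_p$. Let $\St:S_p\to S_p[\delta]$ be the ring homomorphism with
\[
\St(\gamma)=\prod_{j\in\F_p}(\gamma+j\delta)=\gamma^p-\delta^{p-1}\gamma\qquad(\gamma\in Q).
\]
For $u,v,w\in W^P$ let $\mathsf c_{u,v}^{w,d}\in S_p[\delta]$ be the reduction modulo $p$ of the restriction to $a^{(p)}$ of the class $\mathsf c$ with $\bu=(u,\dots,u,v)$. Define
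\[
Q\Sigma_{\sigma^u}(\sigma^v)=\sum_{w,d}\mathsf c_{u,v}^{w,d}\,q^d\sigma^w .
\]
Extend this linearly over $S_p[\delta][q^{\pm1}]$ in the argument. Extend it additively in the subscript, with $Q\Sigma_{cq^\la\sigma^u}=\St(c)q^{p\la}Q\Sigma_{\sigma^u}$. Up to sign conventions this is the quantum Steenrod operator of \cite{SW}, in its equivariant form \cite{Lee}, computed with the integrable complex structure. No perturbation is needed because $X$ is convex, and we take the formula as the definition.

Roots are primitive in $Q$, so \eqref{E:KK} can be reduced modulo any prime. For $\xi=\sum_\la c_\la t_\la\in H_*^{\bar T}(\Gr;\F_p)$ put
\[
\Fr(\xi)=\sum_\la\St(c_\la)\,t_{p\la}.
\]

\begin{thm}\label{thm:steenrod}
Let $p$ be any prime, $\xi\in H_*^{\bar T}(\Gr;\F_p)$ and $\eta\in H_*^{\bar T\times\Gm}(\Gr;\F_p)$. Then $\Fr(\xi)\,\eta$ lies in $H_*^{\bar T\times\Gm}(\Gr;\F_p)$, and
\[
\Psi(\Fr(\xi)\,\eta)=Q\Sigma_{\Psi(\xi)}(\Psi(\eta)).
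\]
Explicitly, let $u,v,w\in W^P$, and let $x=ut_\kappa$ and $y=vt_\kappa$ with $\kappa$ deep. Let $z\in(W^P)_\af$ correspond to $(wW_P,d+(p+1)\kappa)$. Then
\begin{equation}\label{E:closed}
\mathsf c_{u,v}^{w,d}=\sum_{\la,\mu}\St\bigl(c_x^\la|_{\delta=0}\bigr)\,c_y^\mu\;\xi^z(t_{p\la+\mu}).
\end{equation}
\end{thm}
\begin{proof}
For any $x,y,z\in W_\af^-$ we compute the restriction of $\mathsf b(x,\dots,x,y;z)$ to $a^{(p)}$. Use the rotations to identify the affine Grassmannians at the points $\zeta^j$. Then we must integrate $\gl^*\xi^z$ over $\Sigma_x^p\times\Sigma_y$, where $\boldsymbol\mu_p$ permutes the first $p$ factors and acts on the last by loop rotation.

We apply the localization theorem \cite{Qui} to the elementary abelian group $A=\bar T[p]\times\boldsymbol\mu_p$. Nothing is lost, since $S_p[\delta]$ embeds in $H^*(BA;\F_p)$ and its nonzero elements are not zero divisors there. Every root is nontrivial on $\bar T[p]$, so $\bar T[p]$ and $\bar T$ have the same fixed points on a Bott-Samelson variety. The fixed points of $A$ are therefore the points $(\epsilon,\dots,\epsilon,\epsilon')$. The tangent space of $\Sigma_x^p$ at $(\epsilon,\dots,\epsilon)$ is the tensor product of $T_\epsilon\Sigma_x$ with the regular representation of $\boldsymbol\mu_p$. Its Euler class is $\St(\mathrm{eu}(\epsilon)|_{\delta=0})$.

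Suppose that $\epsilon$ and $\epsilon'$ lie over $t_\la$ and $t_\mu$. The $T$-bundle with modifications $t_\la$ at all the $\zeta^j$ and $t_\mu$ at $0$ is isomorphic to the one with the single modification $t_{p\la+\mu}$ at $0$. The isomorphism is given by the value of the cocharacter $\la$ on the function $1-t^{-p}$. This function is $\boldsymbol\mu_p$-invariant and equals $1$ at $\infty$, so the isomorphism is $A$-equivariant. Hence $\gl^*\xi^z$ restricts to $\xi^z(t_{p\la+\mu})$ at this fixed point.

Summing over the fixed points and using \eqref{E:KK}, we find that the restriction of $\mathsf b$ is the right side of \eqref{E:closed}. Since $t_{p\la}$ acts trivially on $S_p[\delta]$, this is the coefficient of $\xi_z$ in $\Fr(\xi_x)\xi_y$. In particular that coefficient is a polynomial.

Theorem~\ref{thm:classes} now gives \eqref{E:closed}. It also shows that $\Psi(\Fr(\xi_x)\xi_y)$ and $Q\Sigma_{\Psi(\xi_x)}(\Psi(\xi_y))$ have the same coefficient at each $z\in W_\af^-\cap(W^P)_\af$. By \eqref{E:shift}, replacing $y$ by $yt_\kappa$ multiplies both by $q^\kappa$. Taking $\kappa$ deep shows that all their coefficients agree.
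\end{proof}

\begin{ex}
Let $X=\PP^1$, with point class $\sigma$, and let $\tau=t_{\al^\vee}$. Write $\xi_l$ for the Schubert class of length $l$, so that $\Psi(\xi_{2j})=q^{-j}$ and $\Psi(\xi_{2j-1})=q^{-j}\sigma$. We have $\xi_1=(\tau-1)/(\al-\delta)$, hence $\Fr(\xi_1)=(\tau^p-1)/(\al^p-\delta^{p-1}\al)$. With $[j]=\al-j\delta$,
\[
\tau^3=1+3[3]\xi_1+3[3][4]\xi_2+4[2][3][4]\xi_3+[2][3][4][5]\xi_4+[1][2][3][4][5]\xi_5 .
\]
For $p=3$ we have $[2][3][4]=\al^3-\delta^2\al$, and Theorem~\ref{thm:steenrod} gives
\[
Q\Sigma_\sigma(1)=(\al^2-\delta^2)\sigma+q\sigma+(\al+\delta)q .
\]
At $q=0$ this is the classical power $\sigma^3-\delta^2\sigma$, and at $\delta=0$ it is $\sigma*\sigma*\sigma$. The term $\delta q$ is seen by neither specialization.
\end{ex}

\section{Application to quantum $K$-theory}
The affine spaces in Theorem~\ref{thm:main} make cycle classes vanish, but they do not affect coherent cohomology. The next result therefore needs no hypothesis on $e$.

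\begin{thm}\label{thm:derived}
Let $x_1,\dots,x_n\in W_\af^-$ and $z\in W_\af^-\cap(W^P)_\af$. In the derived category of $\Gamma$-equivariant coherent sheaves on $\cF$,
\[
R\pi_*\OO_{\ol\cA}\cong R\pi_*\OO_{\ol\cQ}.
\]
\end{thm}
\begin{proof}
Let $V$ be an equivariant resolution of the closure of $\cR^\circ$ in $\ol\cA\times_\cF\ol\cQ$. By Theorem~\ref{thm:main}, the projective map $V\to\ol\cA$ is birational, and the projective map $V\to\ol\cQ$ is surjective with irreducible rational general fibre.

We use the following consequence of Koll\'ar's theorem \cite[Theorem 7.1]{Kol}, as in \cite{BM}. If $h:V\to Z$ is a projective surjection from a smooth variety to a variety with rational singularities, and the general fibre is irreducible and rational, then $\OO_Z\to Rh_*\OO_V$ is an isomorphism. By Lemma~\ref{lem:compact} this applies to both maps. So both sides are equivariantly isomorphic to the derived pushforward of $\OO_V$ to $\cF$.
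\end{proof}

Let $\OO_x=\sum_\mu k_x^\mu t_\mu$ be the class of $\OO_{\ol\Omega_x}$ in the localized $\bar T\times\Gm$-equivariant $K$-homology of $\Gr$. Let $\OO^z$ be the class of the structure sheaf of $\ol{\fB^z}$. Let $\psi^m$ be the Adams operation $e^\gamma\mapsto e^{m\gamma}$.

\begin{cor}\label{cor:adams}
Let $m\ge1$ and $\bx=(x,\dots,x,y)$, with $m$ copies of $x$. For general $h\in\bar T$, the trace of $(h,\zeta)\in\bar T\times\boldsymbol\mu_m$ on the derived fibre of $R\pi_*\OO_{\ol\cQ}$ at $(a^{(m)},B,\dots,B)$ is the value at $(h,\zeta)$ of
\[
\sum_{\la,\mu}\psi^m\bigl(k_x^\la|_{e^\delta=1}\bigr)\,k_y^\mu\;\OO^z(t_{m\la+\mu}).
\]
\end{cor}
\begin{proof}
By Theorem~\ref{thm:derived}, Lemma~\ref{lem:compact} and the rational singularities of Schubert varieties, this derived fibre is the cohomology of the derived pullback of $\OO_{\ol{\fB^z}}$ to $\Sigma_x^m\times\Sigma_y$. Apply the holomorphic Lefschetz formula. The fixed points, and the restrictions to them, are as in the proof of Theorem~\ref{thm:steenrod}. Each weight $\gamma$ of the cotangent space of $\Sigma_x$ contributes $\prod_j(1-\zeta^je^{\bar\gamma})=1-e^{m\bar\gamma}$ to the denominator.
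\end{proof}

\begin{remark}\label{R:Kato}
The case $m=1$ recovers the $K$-theoretic Peterson homomorphism of \cite{Kat1,Kat2,CL}. Put $\Psi_K(\OO_{ut_\la})=q^\la[\OO_{X^u}]$ for all $ut_\la\in W_\af^-$, and let $z=wt_\nu\in W_\af^-\cap(W^P)_\af$. For $m=1$ the trace is a three-point $K$-theoretic Gromov-Witten invariant. So the corollary says that $\ip{\OO_x\OO_y,\OO^z}$ is the coefficient of $q^\nu$ in the quantum $K$-pairing of $\Psi_K(\OO_x)*\Psi_K(\OO_y)$ with $[\OO_{X_w}]$. By the case $y=\id$ and linearity, it is also the same coefficient for $\Psi_K(\OO_x\OO_y)$. The identity $\OO_y\OO_{t_\kappa}=\OO_{yt_\kappa}$ removes the restriction $z\in W_\af^-$, as in Remark~\ref{R:LS}. Since the pairing is nondegenerate, $\Psi_K$ is multiplicative.
\end{remark}

\begin{thebibliography}{LLMS}
\bibitem[BL]{BL} S. Bai and J. H. Lee, \emph{3D mirror symmetry in positive characteristic}, preprint, 2025.
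\bibitem[BeL]{BeL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I 320 (1995).
\bibitem[BF]{BF} A. Braverman and M. Finkelberg, \emph{Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds}, J. Amer. Math. Soc. 27 (2014).
\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[BM]{BM} A. Buch and L. Mihalcea, \emph{Quantum $K$-theory of Grassmannians}, Duke Math. J. 156 (2011).
\bibitem[CCL]{CCL} K. F. Chan, K. Chan and C. H. E. Lam, \emph{Quantum cohomology, shift operators, and Coulomb branches}, arXiv:2505.23340.
\bibitem[Cho]{Cho} C. H. Chow, \emph{Peterson-Lam-Shimozono's theorem is an affine analogue of quantum Chevalley formula}, arXiv:2110.09985.
\bibitem[CL]{CL} C. H. Chow and N. C. Leung, \emph{Quantum $K$-theory of $G/P$ and $K$-homology of affine Grassmannian}, preprint, 2022.
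\bibitem[Fuk]{Fuk} K. Fukaya, \emph{Morse homotopy and its quantization}, in: Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.
\bibitem[FP]{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).
\bibitem[GMP]{GMP} E. Gonz\'alez, C. Y. Mak and D. Pomerleano, \emph{Affine nil-Hecke algebras and quantum cohomology}, Adv. Math. 415 (2023).
\bibitem[GHKR]{GHKR} U. G\"ortz, T. Haines, R. Kottwitz and D. Reuman, \emph{Dimensions of some affine Deligne-Lusztig varieties}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).
\bibitem[HY]{HY} X. He and Q. Yu, \emph{Affine realization of tilted Richardson varieties}, arXiv:2610.14991.
\bibitem[Hof]{Hof} N. Hoffmann, \emph{On moduli stacks of $G$-bundles over a curve}, in: Affine flag manifolds and principal bundles, Birkh\"auser, 2010.
\bibitem[Kat1]{Kat1} S. Kato, \emph{Loop structure on equivariant $K$-theory of semi-infinite flag manifolds}, arXiv:1805.01718.
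\bibitem[Kat2]{Kat2} S. Kato, \emph{On quantum $K$-groups of partial flag manifolds}, arXiv:1906.09343.
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).
\bibitem[KK]{KK} B. Kostant and S. Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac-Moody group $G$}, Adv. Math. 62 (1986).
\bibitem[Kum]{Kum} S. Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.
\bibitem[KS]{KS} S. Kumar and K. Schwede, \emph{Richardson varieties have Kawamata log terminal singularities}, Int. Math. Res. Not. (2014).
\bibitem[LLMS]{LLMS} T. Lam, C. Li, L. Mihalcea and M. Shimozono, \emph{A conjectural Peterson isomorphism in $K$-theory}, arXiv:1705.03435.
\bibitem[LS]{LS} T. Lam and M. Shimozono, \emph{Quantum cohomology of $G/P$ and homology of affine Grassmannian}, Acta Math. 204 (2010); arXiv:0705.1386.
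\bibitem[Lee]{Lee} J. H. Lee, \emph{Quantum Steenrod operations of symplectic resolutions}, preprint, 2023.
\bibitem[LL]{LL} N. C. Leung and C. Li, \emph{Gromov-Witten invariants for $G/B$ and Pontryagin product for $\Omega K$}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem[Lon]{Lon} G. Lonergan, \emph{Steenrod operators, the Coulomb branch and the Frobenius twist}, Compos. Math. 157 (2021).
\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem[PRS]{PRS} J. Parkinson, A. Ram and C. Schwer, \emph{Combinatorics in affine flag varieties}, J. Algebra 321 (2009).
\bibitem[Qui]{Qui} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. 94 (1971).
\bibitem[SW]{SW} P. Seidel and N. Wilkins, \emph{Covariant constancy of quantum Steenrod operations}, J. Fixed Point Theory Appl. 24 (2022).
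\bibitem[Wil]{Wil} N. Wilkins, \emph{A construction of the quantum Steenrod squares and their algebraic relations}, Geom. Topol. 24 (2020).
\bibitem[Woo]{Woo} C. Woodward, \emph{On D. Peterson's comparison formula for Gromov-Witten invariants of $G/P$}, Proc. Amer. Math. Soc. 133 (2005).
\end{thebibliography}

\end{document}
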